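# Polynomial mixing for the low-temperature Potts model with monochromatic boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Glauber dynamics of the $q$-state Potts model, $q\ge3$, in a box of side $L$ in $\mathbb Z^d$ whose boundary is red. At low temperature the box may start out filled with large domains of other colors, and equilibrium is reached only when red has eroded them all. We prove that in every dimension $d\ge2$, at all low enough temperatures, the mixing time is at most polynomial in $L$. The dynamics is not monotone, and no bound of the form $\exp(o(L^{d-1}))$ seems to have been known, even for $d=2$. The proof bounds a related dynamics on one side by a monotone chain. This lets us replace the box by a helical cylinder in which the interface has a single level line, and we move that line through the box at polynomial cost.

## 1. Introduction

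The *$q$-state Potts model* on a finite set $\Lambda\subset\mathbb Z^d$ assigns to each site a color $\sigma_x\in\mathbb Z_q$. Two of the colors will be called red and blue. With red boundary conditions, $\sigma_x$ is red for all $x\notin\Lambda$, and the Gibbs distribution at inverse temperature $\beta$ is
$$\pi_\Lambda(\sigma)\propto e^{-\beta\mathcal H(\sigma)},\qquad \mathcal H(\sigma)=\#\{\text{edges }xy:\ \sigma_x\ne\sigma_y\}.$$
In the *Glauber dynamics*, each site of $\Lambda$ is resampled at rate one from its conditional law given the other sites. The mixing time $t_{\rm mix}(\Lambda)$ is the first time at which the law of the process is within total variation distance $1/4$ of $\pi_\Lambda$ from every initial state.

At low temperature and without boundary conditions, the $q$ ordered phases are separated by bottlenecks and mixing is exponentially slow. A red boundary selects one phase. The curvature heuristic of Lifshitz [Li] then predicts that domains of the other colors disappear in a time of order $L^2$, where $L$ is the side of the box.

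For the Ising model ($q=2$) in the plane, a polynomial bound was recently proved by Ganguly and Gheissari [GG], following [Ma, MT, LMST]. These works rest on monotonicity: it suffices to follow the dynamics from the two extremal states, and updates may be censored [PW]. Neither reduction is available for $q\ge3$, where the initial state may be any network of domain walls and junctions. To our knowledge, the best bound for $q\geq 3$ has been the general canonical path estimate $\exp(O(L^{d-1}))$, which does not distinguish a red boundary from a free one.

**Question.** *Does a monochromatic boundary make the low-temperature Potts dynamics mix in polynomial time?*

We show that it does, in every dimension, once the temperature is low enough.

### 1.1. Main result

**Theorem 1 (Polynomial mixing).** *For every $d\ge2$ and $q\ge3$ there is $\beta_0=\beta_0(d,q)$ with the following property. For each $\beta\ge\beta_0$ there is $C=C(d,q,\beta)$ such that, for all $L\ge2$ and all $\Lambda\subset\{1,\dots,L\}^d$, the Glauber dynamics in $\Lambda$ with red boundary conditions satisfies*
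$$t_{\rm mix}(\Lambda)\le L^C .$$

**Remark 1.1.** We prove a polynomial lower bound on the spectral gap. The theorem therefore also holds for the Metropolis dynamics, and for any reversible single-site dynamics whose rates are bounded below. We do not obtain the predicted exponent $2$, and we do not reach the critical temperature.

### 1.2. Related work

The closest earlier result is [GG], which treats $q=d=2$ at all subcritical temperatures. For $q=2$ and $d=3$ see [Su]. For $q\ge3$, monochromatic boundaries have been treated for the Swendsen–Wang dynamics, which recolors whole clusters in one step [GL, BCPSV]. There are also efficient low-temperature samplers based on contour expansions and on restricted chains [HPR, CGGPSV]. They do not control the Glauber dynamics from a state with large domains.

The guiding idea of this work comes from the study of the SOS surface above a wall by Caputo, Lubetzky, Martinelli, Sly and Toninelli [CLMST]. They use monotonicity to enlarge the domain and change the boundary conditions until only one level line remains, away from the boundary, and then they move that line by local steps. We apply this scheme to a dynamical problem, in a model where the monotonicity first has to be supplied.

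Several other ingredients have known sources.

- The representation that singles out one color, and its positive correlations, go back to [Ch, CM, Ha]. It was used for Potts interfaces in [CGL].
- Exchanging two samples on their disagreement clusters appears in [vdB, Sh]. Using the second sample to encode a path is the method of [JS]. See [GS] for a recent use of equilibrium disagreements in low-temperature sampling.
- The reduction, by monotonicity, to functional inequalities with small additive errors is a main idea of [GG].
- Peierls bounds for planar sections of an interface were obtained by reflection positivity in [SV, AGP]. We derive ours from the inequality of [RS, AK].
- Lemma 3.6 is a finite-volume version of a wetting argument from [FP].

### 1.3. On the motion of a single level line

Describe a configuration by its red set $S$ and by random-cluster edges $\omega$ on the other sites. The law of $(S,\omega)$ is monotone if we order states by increasing $S$ and decreasing $\omega$. The obstruction to a monotone dynamics is that large clusters cannot change color by local moves. However, the worst case for red is that all large clusters have the same color. Treating them as connected to each other gives a monotone chain, which is not reversible but bounds the evolution of the red set from below.

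Let $g$ be the expected state of this chain after a long random time, as a function of the initial state. Then $g$ is increasing and almost harmonic. By monotonicity it is almost superharmonic for the dynamics with any less favorable boundary condition. Hence its gradient is small under the corresponding equilibrium measures, and we are free to choose these measures.

We embed $\Lambda$ in a cylinder in which the two-dimensional lattice planes are glued end to end. With blue at the bottom and red at the top, the interface has exactly one level line. We translate a typical configuration by one row, one column at a time, paying a polynomial factor only where the line is cut. It follows that $g$ hardly changes under translation. Repeated translations carry $\Lambda$ from the blue phase to the red phase, so $g$ is almost constant, and the chain has forgotten its initial state.

## 2. General tools

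Fix $d$, $q$ and $\beta\ge\beta_0$. It suffices to consider large $L$. The letters $C,c$ denote positive constants that depend only on $d,q,\beta$ and may change from line to line.

### 2.1. Preliminaries

Put
$$n=10L,\qquad R=(L+1)^{d-2},\qquad \rho=nR .$$
Let $\mathbb Y$ be the graph on $\mathbb Z_n\times\mathbb Z$ in which $(i,y)$ is joined to $(i\pm1,y)$ and to $(i,y\pm(L+1)^j)$ for $0\le j\le d-2$. It has degree $2d$. We call $i$ the *column* and $y$ the *height*. Edges of length one are *planar*. Distances and connectivity of sites refer to $\mathbb Y$. We write $\tau$ for the upward shift by one row.

The map
$$\iota(x)=\Big(x_1,\ \sum_{j=2}^d x_j(L+1)^{j-2}\Big)$$
embeds $\Lambda$ as an induced subgraph of $\mathbb Y$. Indeed, a vanishing combination of powers of $L+1$ with integer coefficients in $[-L,L]$ is trivial. The image lies in columns $1,\dots,L$ and at heights $1,\dots,\rho$. We write $\Lambda_s=\tau^s\iota(\Lambda)$.

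A *Potts measure* on $\mathbb Y$ has a finite set of *free* sites, prescribed colors at all other (*frozen*) sites, and weights $e^{-\beta\mathcal H}$. Let $V=\mathbb Z_n\times[1,N]$, where $R<N\le L^{2d}$ will be chosen in Lemma 3.6. The measure $\mu$ has free set $V$ and is blue below $V$ and red above $V$. A Potts measure is *monochromatic* if its free set lies in $V$ and its frozen sites are all red or all blue.

### 2.2. A monotone representation

Let $\pi$ be a Potts measure whose frozen sites are red or blue. Put
$$p=1-e^{-\beta},\qquad p'=\frac{e^\beta-1}{e^\beta+q-2}\le p .$$
Given $\sigma$, let $S$ be its red set. Form the set $\omega$ of *open* edges by keeping, independently with probability $p$, each edge whose endpoints have the same non-red color. The joint law $\hat\pi$ has weights
$$e^{\beta e(S)}(e^\beta-1)^{|\omega|}\,\mathbf 1\{\text{every open edge joins sites of the same non-red color}\},\tag{2.1}$$
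where $e(S)$ counts the edges inside $S$. Here and below, weights are computed in a large finite part of the graph. Given $(S,\omega)$, the clusters of $\omega$ outside $S$ that contain no frozen site have independent uniform non-red colors.

Encode $(S,\omega)$ by a $\{0,1\}$-vector $\xi$ indexed by sites and edges, with $\xi_x=1$ if $x\in S$ and $\xi_e=1$ if $e$ is closed. Summing (2.1) over the colors gives
$$w(\xi)=e^{\beta e(S)}(e^\beta-1)^{|\omega|}(q-1)^{\kappa(\omega)-|S|}\,\mathbf 1\{\xi_x\le\xi_e\text{ whenever }x\in e\}.$$
Here $\kappa$ counts clusters, and the frozen blue sites are regarded as connected to each other. Let $P_a^\pi$ be the conditional probability that $\xi_a=1$ given the other coordinates. For a free site $x$ with $r_x$ red neighbors, and for an edge $e$,
$$P^\pi_x=\mathbf 1\{\text{all edges at $x$ are closed}\}\frac{e^{\beta r_x}}{e^{\beta r_x}+q-1},\qquad
P^\pi_e=\begin{cases}1&\text{if $e$ touches $S$},\\ 1-p&\text{else, if its ends are connected in }\omega\setminus e,\\ 1-p'&\text{otherwise.}\end{cases}\tag{2.2}$$
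For a frozen site, $P_x^\pi=\xi_x$.

Given vectors $\xi^1,\dots,\xi^m$, write $\xi^{[1]}\ge\dots\ge\xi^{[m]}$ for their coordinatewise decreasing rearrangement.

**Lemma 2.1.** *On a finite graph, let $A_{xy}$ be the number of $j$ with $\xi^j_x=1$ and $\xi^j_y=0$. Then*
$$\prod_j w(\xi^{[j]})\ \ge\ \exp\Big(\beta\sum_{\text{edges }xy}\min(A_{xy},A_{yx})\Big)\prod_j w(\xi^j).$$

*Proof.* The rearrangement is obtained by repeatedly replacing a pair of vectors by their maximum and minimum. This operation preserves the constraints $\xi_x\le\xi_e$ and the totals of $|\omega|$ and $|S|$. It does not decrease the total of $\kappa$, since $\kappa(\omega\cup\omega')+\kappa(\omega\cap\omega')\ge\kappa(\omega)+\kappa(\omega')$. Finally, the number of vectors with $\xi_x=\xi_y=1$ increases by exactly $\min(A_{xy},A_{yx})$ under the rearrangement. ∎

We use the following extension of the Ahlswede–Daykin inequality.

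**Theorem 2.2** ([RS, AK]). *Let $f_1,\dots,f_m$ and $g_1,\dots,g_m$ be nonnegative functions on a finite cube $\{0,1\}^I$. If $\prod_jf_j(\xi^j)\le\prod_jg_j(\xi^{[j]})$ for all $\xi^1,\dots,\xi^m$, then $\prod_j\sum_\xi f_j(\xi)\le\prod_j\sum_\xi g_j(\xi)$.*

With $m=2$, these two statements give Holley's comparison. Suppose that $\xi\wedge\xi'\in\mathcal W$ and $\xi\vee\xi'\in\mathcal W'$ whenever $\xi\in\mathcal W$ and $\xi'\in\mathcal W'$. Then $w$ conditioned on $\mathcal W'$ stochastically dominates $w$ conditioned on $\mathcal W$.

### 2.3. Exchanging two configurations

For two configurations let $D=\{x:\sigma_x\ne\sigma'_x\}$. *Exchanging* them on a set $T\subset D$ means interchanging $\sigma_x$ and $\sigma'_x$ for all $x\in T$. This preserves $D$. The total energy is unchanged on every edge except those joining $T$ to $D\setminus T$, and on each of these it changes by at most $2$.

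Let $G$ be a function of the colors in $\Lambda_s$. Write $\sigma^{x,b}$ for $\sigma$ with the color of $x$ changed to $b$, and put
$$\nabla_xG(\sigma)=\max_b|G(\sigma^{x,b})-G(\sigma)|,\qquad \|\nabla G\|_\pi=\sum_{x\in\Lambda_s\text{ free}}\pi(\nabla_xG).$$

**Lemma 2.3.** *Let $\sigma,\sigma'$ be independent samples of Potts measures $\pi,\pi'$. Let $\mathcal B$ be the event that each component of $D$ meeting $\Lambda_s$ is free for both measures and has at most $k$ sites in every column. Then*
$$\mathbb E\big[|G(\sigma)-G(\sigma')|;\mathcal B\big]\le e^{Ck}\|\nabla G\|_\pi .$$

*Proof.* List the sites of these components, one component after another, in an order that depends only on $D$. Within a component, order the sites by column $0,\dots,n-1$ and then by height. For $x\in D\cap\Lambda_s$, let $\sigma^{(x)}$ be the first configuration after exchanging on the set $T_x$ of sites listed before $x$. Then
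$$|G(\sigma)-G(\sigma')|\le\sum_{x\in D\cap\Lambda_s}\nabla_xG(\sigma^{(x)}).$$
An edge from $T_x$ to $D\setminus T_x$ lies in the component of $x$ and has an endpoint in the column of $x$ or in column $0$. There are at most $4dk$ such edges. The exchange on $T_x$ is an involution of $\mathcal B\cap\{x\in D\}$, and it changes probabilities by a factor of at most $e^{8d\beta k}$. So the term of $x$ has expectation at most $e^{8d\beta k}\pi(\nabla_xG)$ on this event. ∎

## 3. The level line in the cylinder

### 3.1. A Peierls estimate

The planar edges form a square grid on the cylinder. Let $\partial\sigma$ be the set of dual edges of this grid that separate different colors. Direct those that separate red from non-red so that red is on their left. The directed edges have equal in-degree and out-degree at every dual vertex.

A *pattern* $F$ is a finite set of dual edges, some of which are directed. It *occurs* if $F\subset\partial\sigma$, with the same edges directed and in the same way. Let $u(F)$ be the number of edges of $F$ directed to the right minus the number directed to the left. There is an absolute constant $C_0$ such that at most $C_0^\ell$ connected patterns of $\ell$ edges come within planar distance $\ell$ of a given point. Put $\theta=qe^{-\beta/2}$, which is small when $\beta_0$ is large.

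**Proposition 3.1.** *For every pattern, $\mu(F\text{ occurs})\le\theta^{|F|-|u(F)|}$. Under a monochromatic measure the probability is at most $\theta^{|F|}$.*

*Proof.* In the usual random-cluster coupling of a monochromatic measure, each edge is closed with conditional probability at most $qe^{-\beta}$. Edges separating different colors are closed, which gives the second claim.

Under $\hat\mu$, given $S$, each edge outside $S$ is closed with conditional probability at most $1-p'\le\theta$. So it suffices to prove the first claim when all edges of $F$ are directed. We may assume that $F$ can occur. Let $F$ have $n_+$ edges directed to the right, $n_-$ directed to the left, and $n_0$ vertical edges. Then $|F|-|u(F)|=n_0+2\min(n_+,n_-)$.

Take a large integer $m$, and consider $w$ on $\mathbb Z_n\times[-R,N+m+R]$ with no frozen sites. For $1\le t\le m$, let $\mathcal W_t$ be the set of $\xi$ that equal $0$ on all sites and edges in $\{y\le t\}$ and equal $1$ on all sites in $\{y>N+t\}$. Let $Z_t=w(\mathcal W_t)$. Conditioned on $\mathcal W_t$, the set $S$ has the law of the red set of $\tau^t\sigma$ with $\sigma\sim\mu$.

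Consider the $2nm$ maps $\phi(i,y)=(\pm i+i_0,\,y+t)$ with $i_0\in\mathbb Z_n$ and $1\le t\le m$. The occurrence of $F$ prescribes which sites are red and non-red along $F$. Let $f_\phi$ be $w$ restricted to those $\xi\in\mathcal W_t$ that obey the image of this prescription under $\phi$. By symmetry,
$$\sum_\xi f_\phi(\xi)=Z_t\,\mu(F\text{ occurs}).$$

Choose one vector from the support of each $f_\phi$. Each $\mathcal W_t$ is an interval of the cube, and both of its endpoints decrease with $t$. Hence the $j$-th rearranged vector belongs to $\mathcal W_{\lceil j/2n\rceil}$.

Now take a planar edge $xy$ with heights in $[N+2,m]$. Each planar edge parallel to $xy$ and crossed by $F$ is mapped onto $xy$ by exactly two of the maps $\phi$. If $xy$ is horizontal, these two maps give opposite orientations, so $\min(A_{xy},A_{yx})\ge n_0$. If $xy$ is vertical, then $\min(A_{xy},A_{yx})\ge2\min(n_+,n_-)$. Lemma 2.1 and Theorem 2.2 give
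$$\prod_{t=1}^m\big(Z_t\,\mu(F\text{ occurs})\big)^{2n}\le e^{-\beta n(m-N-2)(|F|-|u(F)|)}\prod_{t=1}^mZ_t^{2n}.$$
Take the root of order $2nm$ and let $m\to\infty$. ∎

### 3.2. Regular configurations

Throughout, $1\le k\le\sqrt L$. A configuration of $\mu$ or $\tau\mu$ is *$k$-regular* if:

- $\partial\sigma$ has exactly one connected component $\Gamma$ with at least $k$ edges, called the *level line*;
- $\Gamma$ crosses every column;
- any two vertices of $\Gamma$ at horizontal distance $b$ differ in height by at most $2b+6k$.

A configuration of a monochromatic measure is *$k$-regular* if no component has $k$ or more edges.

Let $H_i(\sigma)$ be the least $y$ such that the largest component of $\partial\sigma$ separates $(i,y)$ from $(i,y+1)$. Set $H_i=0$ if this is undefined.

**Lemma 3.2.** *Under $\mu$ or a monochromatic measure, $\sigma$ is $k$-regular with probability at least $1-L^Ce^{-k}$.*

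*Proof.* The monochromatic case is a union bound over connected patterns. For $\mu$, Proposition 3.1 and a union bound exclude the following, up to probability $L^Ce^{-k}$:

(a) a directed trail of length $\ell\ge k$ with $|u|\le\ell/2$;

(b) two edge-disjoint directed cycles with $u=n$ and $u=-n$;

(c) a connected pattern with at least $k$ edges and $u=0$.

Decompose the directed edges of $\partial\sigma$ into simple cycles. Each has $u\in\{-n,0,n\}$, and these values sum to $n$. By (b), exactly one cycle $\gamma$ has $u=n$, and all others have $u=0$. Every component of $\partial\sigma\setminus\gamma$ then has $u=0$, so by (c) it has fewer than $k$ edges. Thus the component $\Gamma$ containing $\gamma$ is the only large one, and it lies within planar distance $k$ of $\gamma$.

By (a), $|\gamma|<2n$. Two vertices of $\gamma$ at horizontal distance $b$ split it into two trails, with displacements $u$ and $n-u$. Since $|u|+|n-u|<2n$, one of these displacements is $\pm b$. By (a), that trail has length at most $\max(k,2b)$. The bound $2b+6k$ for $\Gamma$ follows. ∎

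A *bubble* is a component of $\partial\sigma$ with fewer than $n$ edges. It misses some column, so it has $u=0$. Its *box* is the set of sites inside its bounding rectangle.

**Lemma 3.3.** *Let $\sigma$ be $k$-regular and let $(i,y)$ belong to no box. If $\sigma$ has a level line, then this site is red when $y>H_i+6k$ and blue when $y\le H_i$. In the monochromatic case it has the frozen color.*

*Proof.* Label each planar edge by its color increment in $\mathbb Z_q$. The increments around any dual vertex sum to zero. Hence the total increment that a component of $\partial\sigma$ contributes along a column is the same for all columns. For a bubble it is zero.

Walk along column $i$ from far above to $(i,y)$. Since this site is in no box, we cross either all or none of the edges that a given bubble has across this column. If $y>H_i+6k$, or if there is no level line, we cross nothing else. For $y\le H_i$, walk from far below instead. ∎

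For a pair $(\sigma,\sigma')$, a *cloud* is a connected component of the union of all boxes of $\sigma$ and of $\sigma'$. The pair is *$k$-regular* if both configurations are $k$-regular and:

**(C1)** every cloud has diameter at most $k$;

**(C2)** for every band of $k$ consecutive rows and every column, the clouds that meet or are adjacent to the band have in total at most $k$ sites in that column.

In particular, each cloud then has at most $k$ sites per column. The next lemma is proved in Appendix A.1. It requires no independence.

**Lemma 3.4.** *If each of $\sigma,\sigma'$ has law $\mu$, law $\tau\mu$, or a monochromatic law, then the pair is $k$-regular with probability at least $1-L^Ce^{-k}$.*

**Lemma 3.5.** *Let $(\sigma,\sigma')$ be a $k$-regular pair with level lines of heights $H_i$ and $H_i'$. Let $X$ be the set of sites that are neither red in both configurations nor blue in both. There is a set $Z^*$ such that:*

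1. *every connected subset of $X$ lies in $Z^*$ or in a single cloud;*
2. *$Z^*$ has at most $C(k+|H_i-H'_i|)$ sites in column $i$;*
3. *all heights in $Z^*$ lie between $\min_i(H_i\wedge H_i')-2\rho$ and $\max_i(H_i\vee H'_i)+2\rho$.*

*Proof.* Let
$$Z=\{(i,y):H_i\wedge H'_i<y\le H_i\vee H'_i+6k\}.$$
Let $Z^*$ be the union of $Z$ and all clouds that meet it or are adjacent to it. By Lemma 3.3, $X\setminus Z$ is covered by clouds, which gives (1). By (C1), $Z^*$ lies within distance $k+1$ of $Z$, which gives (3).

A cloud in $Z^*$ that meets column $i$ meets, or is adjacent to, a site of $Z$ at most $k+1$ columns away. In these columns, regularity confines $Z$ to $|H_i-H'_i|+Ck$ consecutive rows. Cover these rows by bands and apply (C2). ∎

### 3.3. Repulsion from the walls

**Lemma 3.6.** *One can choose $N\le L^{2d}$ and a dual vertex $o$, with first coordinate $5L+\frac12$ and at least $100\rho$ rows from both ends of $V$, such that the event*
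$$\mathcal A=\{\partial\sigma\text{ contains a self-avoiding path of length $L$ starting at }o\}$$
*has $\mu(\mathcal A)\ge1/(2N)$.*

*Proof.* Let $\pi^{\rm r}$ have free set $V$ and be red at both ends. Let $r_N$ be the partition function of $\mu$ divided by that of $\pi^{\rm r}$. At most $d\rho$ edges join $V$ to the lower wall, so $|\log r_N|\le\beta d\rho$.

Put $m=200\rho$. By the pigeonhole principle, some multiple $N$ of $m$ with $3m\le N\le C\rho^2\le L^{2d}$ satisfies $r_{N-m}/r_N\ge0.99$. This ratio equals
$$\frac{\mu(\text{the top $m$ rows of $V$ are red})}{\pi^{\rm r}(\text{the top $m$ rows of $V$ are red})}.$$
Expand both probabilities site by site, starting with $x=(5L,N-m+1)$. By Holley's comparison, each ratio of conditional probabilities is at most $1$. Here a blue wall is represented by $\xi=0$ and a red wall by $\xi=1$. Therefore
$$\mu(\sigma_x\text{ is red})\ge0.99\,\pi^{\rm r}(\sigma_x\text{ is red}).$$

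Take $k=\lfloor(\log L)^2\rfloor$. Under either measure, a given site lies in a box with probability at most $\sum_{\ell\ge1}(C_0\theta)^\ell<10^{-3}$. Lemmas 3.2 and 3.3 now give $\mu(\sigma_x\text{ is red})\ge0.98$. By reflection and exchange of red and blue, $(5L,m)$ is blue with the same probability.

So with probability at least $0.9$, the configuration is $k$-regular and $m-6k\le H_{5L}\le N-m$. Choose the most likely value of $H_{5L}$ on this event, and let $o$ be the right endpoint of the corresponding dual edge. ∎

From now on $N$ and $o$ are fixed, and we translate $V$ vertically so that $o$ has height $\frac12$. If $\sigma\in\mathcal A$ is $k$-regular, then its level line passes through $o$. Consequently
$$\text{the level lines of $\sigma$ and of $\tau\sigma$ lie in }\{|y|\le2\rho\}.\tag{3.1}$$

## 4. Transport from blue to red

### 4.1. The main estimate

Let $G:\mathbb Z_q^\Lambda\to[0,1]$, and let $G_s$ be the same function read on $\Lambda_s$. Call a pair $(\pi,s)$ *admissible* if $|s|\le10\rho$ and one of the following holds:

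- **Type I:** $\pi$ is $\mu$ or monochromatic, and no site of $\Lambda_s$ is frozen red.
- **Type II:** $\pi$ is monochromatic, and every site outside $\Lambda_s$ is frozen red.

Let $\delta(G)$ be the maximum of $\|\nabla G_s\|_\pi$ over admissible pairs.

**Proposition 4.1.** *For every $G$ and every $1\le k\le(\log L)^2$,*
$$|G(\text{all red})-G(\text{all blue})|\le L^C\big(e^{-k}+e^{Ck}\delta(G)\big).$$

### 4.2. Resampling a thin set

**Lemma 4.2.** *Let $k\le\sqrt L$ and $|s|\le10\rho$. Let $W\subset V$ be such that $W\cap\{|y|\le10\rho\}$ is covered by two strips, each of at most $k$ consecutive columns. Let $G_{s,W}$ be the conditional expectation of $G_s$ under $\mu$ given the colors outside $W$. Then*
$$\mu\big(|G_s-G_{s,W}|;\mathcal A\big)\le e^{Ck}\delta(G)+L^Ce^{-k}.$$

*Proof.* Sample $\sigma\sim\mu$ and resample $W$ to obtain $\sigma'$. Suppose that $\sigma\in\mathcal A$ and that the pair is $k$-regular.

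Given a column $i$, choose a column $i'$ within distance $Ck$ of $i$ and at distance more than $k+1$ from both strips. Take a connected set of $k$ edges of the level line of $\sigma$ that contains its lowest edge across column $i'$. By (3.1), the sites along this set are outside $W$. So the set is contained in $\partial\sigma'$, and hence in the level line of $\sigma'$. Regularity gives $|H_i-H'_i|\le Ck$ for all $i$.

By Lemma 3.5, every component of $D\subset W$ has at most $Ck$ sites per column. Apply Lemma 2.3 conditionally on the colors outside $W$, and then average. Lemma 3.4 bounds the probability that the pair is not regular. ∎

### 4.3. Shifting part of a configuration

Let $k\le(\log L)^2$. For $-L\le j\le2L$, define the rectangles
$$U_j=[-2L,j]\times[-30\rho,30\rho],\qquad U'_j=[-2L+3k,\,j-3k]\times[-20\rho,20\rho].$$
Let $U_j^+$ be the set of sites within distance $k$ of $U_j$. The event $\mathcal A$ does not depend on the colors in $U_j^+$.

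**Lemma 4.3.** *On an extension of the probability space of $\sigma\sim\mu$, there are a configuration $\sigma^j$ and an event $\mathcal E_j$ with $\mathbb P(\mathcal E_j^c)\le L^Ce^{-k}$ such that:*

1. *$\sigma^j=\tau\sigma$ on $U'_j$, and $\sigma^j=\sigma$ outside $U_j^+$;*
2. *$\mathbb E[f(\sigma^j);\,\sigma\in\mathcal A,\ \mathcal E_j]\le e^{Ck}\mu(f)$ for every $f\ge0$.*

*Proof.* Let $h=(H_{-2L},H_j,\mathbf 1_{\mathcal A})$, which takes at most $L^C$ values. Let $\alpha$ be a conditionally independent copy of $\sigma$ given $h(\sigma)$, so that $\alpha\sim\mu$. Let $\mathcal E_j$ be the event that:

- the value $h(\sigma)$ has $\mu$-probability at least $e^{-k}$;
- both pairs $(\sigma,\alpha)$ and $(\alpha,\tau\sigma)$ are $k$-regular.

By Lemma 3.4, $\mathbb P(\mathcal E_j^c)\le L^Ce^{-k}$. On $\mathcal E_j$, the law of $(\sigma,\alpha)$ has density at most $e^k$ with respect to $\mu\otimes\mu$.

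For any pair of configurations, call a component of $D$ *short* if its diameter is at most $k$, and *long* otherwise. Given a rectangle $U$, let $\Phi_U$ exchange the pair on all short components that meet $U$, and on the part of each long component that lies in $U$. This set depends only on $D$, so $\Phi_U$ is an involution. It interchanges the two configurations on $U$, and changes nothing at distance more than $k$ from $U$. The total energy changes by at most twice the number of edges that leave $U$ from a site of a long component.

Define
$$(\bar\sigma,\bar\alpha)=\Phi_{U_j}(\sigma,\alpha),\qquad(\sigma^j,\zeta)=\Phi_{U'_j}(\bar\sigma,\tau\bar\alpha).$$
On the set of sites within distance $k+1$ of $U'_j$, we have $(\bar\sigma,\tau\bar\alpha)=(\alpha,\tau\sigma)$. This proves (1). It also shows that these two pairs have the same short components meeting $U'_j$, and hence the same sites of long components in $U'_j$.

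Both exchanges take place far from the walls. So $(\sigma,\alpha)\mapsto(\sigma^j,\tau^{-1}\zeta)$ is a bijection of the support of $\mu\otimes\mu$.

Now assume $\sigma\in\mathcal A$ and $\mathcal E_j$. Then also $\alpha\in\mathcal A$. By Lemma 3.5, (C1) and (3.1), the long components of $(\sigma,\alpha)$ and of $(\alpha,\tau\sigma)$ lie in the respective sets $Z^*$, inside $\{|y|\le4\rho\}$. They can therefore leave the rectangles only through the left and right sides.

The level lines of $\sigma$ and $\alpha$ have equal heights in the two end columns of $U_j$. By regularity, those of $\alpha$ and $\tau\sigma$ differ by at most $Ck$ in the end columns of $U'_j$. By Lemma 3.5(2), each exchange changes the total energy by at most $Ck$. Since $\mathcal H$ is invariant under $\tau$,
$$\mu(\sigma)\mu(\alpha)\le e^{Ck}\mu(\sigma^j)\mu(\tau^{-1}\zeta).$$
Multiply by $e^kf(\sigma^j)$ and sum, using the bijection. This gives (2). ∎

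### 4.4. Conclusion: proof of Proposition 4.1

Write $\varepsilon=L^C(e^{-k}+e^{Ck}\delta(G))$, where $C$ may increase from line to line.

*Step 1: one row.* Construct all the $\sigma^j$ from the same $\sigma$. By Lemma 4.3(1), $\sigma^j$ and $\sigma^{j+1}$ agree outside $W=U_{j+1}^+\setminus U'_j$. Thus $G_{s,W}(\sigma^j)=G_{s,W}(\sigma^{j+1})$. Moreover, both configurations belong to $\mathcal A$ when $\sigma$ does.

Lemma 4.2 applies to $W$ with any parameter $k'\in[5k,\sqrt L]$. Use Lemma 4.3(2) with $f=|G_s-G_{s,W}|\mathbf 1_{\mathcal A}$ to get
$$\mathbb E\big[|G_s(\sigma^j)-G_s(\sigma^{j+1})|;\,\sigma\in\mathcal A\big]\le L^Ce^{-k}+2e^{Ck}\big(e^{Ck'}\delta(G)+L^Ce^{-k'}\big).$$
Taking $k'$ to be a large constant multiple of $k$ makes this at most $\varepsilon$.

The set $\Lambda_s$ is disjoint from $U^+_{-L}$ and contained in $U'_{2L}$. Hence $G_s(\sigma^{-L})=G_s(\sigma)$ and $G_s(\sigma^{2L})=G_s(\tau\sigma)=G_{s-1}(\sigma)$. Summing over $j$, and then over $s$, gives
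$$|\mu(G_{10\rho};\mathcal A)-\mu(G_{-10\rho};\mathcal A)|\le\varepsilon.\tag{4.1}$$

*Step 2: the pure phase.* Let $s=10\rho$, and let $\pi_0$ have free set $V$ and be red at both ends. Take independent $\sigma\sim\mu$ and $\sigma'\sim\pi_0$. Suppose that $\sigma\in\mathcal A$ and the pair is $k$-regular.

By Lemma 3.3, $D\cap\{y>3\rho\}$ is covered by clouds. By (C1), a cloud meeting $\Lambda_s$ is not adjacent to $\{y\le3\rho\}$. So each component of $D$ meeting $\Lambda_s$ lies in one cloud, inside $V$. Lemmas 2.3 and 3.4 yield
$$|\mu(G_s;\mathcal A)-\mu(\mathcal A)\pi_0(G_s)|\le\varepsilon.\tag{4.2}$$

*Step 3: the ground state.* Freeze the sites of $V$ to red one at a time, beginning with those outside $\Lambda_s$. This gives measures $\pi_0,\pi_1,\dots,\pi_{|V|}$, each admissible together with $s$. The measure $\pi_{j+1}$ is $\pi_j$ conditioned on an event of probability at least $e^{-2d\beta}/q$. Hence
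$$|\pi_{j+1}(G_s)-\pi_j(G_s)|\le C\,(\pi_j\otimes\pi_j)\big(|G_s(\sigma)-G_s(\sigma')|\big)\le\varepsilon .$$
The last inequality follows from Lemmas 2.3 and 3.4, since for a regular monochromatic pair $D$ is covered by clouds. Summing over $j$ gives $|\pi_0(G_s)-G(\text{all red})|\le\varepsilon$.

Steps 2 and 3 apply equally to blue, with $s=-10\rho$, and there all the measures are of Type I. Combine these bounds with (4.1) and (4.2), and divide by $\mu(\mathcal A)\ge L^{-C}$. ∎

## 5. Proof of Theorem 1

Fix an integer $K\ge1$. A subset of $\Lambda$ is *thin* if it has at most $K$ sites in each hyperplane $\{x_1=i\}$, and *thick* otherwise. Subsets of thin sets are thin. Let $I$ be the set of sites and edges of $\Lambda$, so that $|I|\le(d+1)L^d$.

### 5.1. A monotone chain

The *lower chain* lives on $\{0,1\}^I$. Each coordinate $a$ has a rate-one clock. When it rings, we draw an independent uniform variable $\mathsf u\in[0,1]$ and set $\xi_a=\mathbf 1\{\mathsf u\le P_a(\xi)\}$.

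The probabilities $P_a$ are those in (2.2) for $\pi_\Lambda$, with one change: **the ends of $e$ also count as connected when both lie in thick clusters of $\omega\setminus e$.**

Each $P_a$ is an increasing function of $\xi$. If all trajectories use the same clocks and uniform variables, their order is therefore preserved. The generator is
$$\mathcal Lf=\sum_{a\in I}(P_a-\xi_a)\,\partial_af,$$
where $\partial_af$ is the value of $f$ with $\xi_a=1$ minus its value with $\xi_a=0$.

Let $\lambda>0$, and let $T$ be an independent exponential time of rate $\lambda$. Define
$$M(\xi)=\frac1{|I|}\sum_a\xi_a,\qquad g(\xi)=\mathbb E_\xi M(\xi_T).$$
Then $g$ is increasing, takes values in $[0,1]$, and satisfies $\mathcal Lg=\lambda(g-M)$. In particular $|\mathcal Lg|\le\lambda$.

For a coloring $\sigma$ of $\Lambda$, let $G(\sigma)$ be the expectation of $g(\xi)$ when $\omega$ is sampled from $\sigma$ as in Section 2.2.

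**Lemma 5.1.** *If $K\le(\log L)^2$, then $\delta(G)\le L^C(\lambda+e^{-cK})^{1/2}$.*

*Proof.* Let $(\pi,s)$ be admissible, and identify $\Lambda$ with $\Lambda_s$. The operator
$$\mathcal L^\pi=\sum_{a\in I}(P_a^\pi-\xi_a)\partial_a$$
is reversible for the law of $\xi$ under $\hat\pi$. Thus $\hat\pi(\mathcal L^\pi g)=0$, and
$$\mathcal D:=\sum_{a\in I}\hat\pi\big(P^\pi_a(1-P^\pi_a)(\partial_ag)^2\big)=-\hat\pi(g\,\mathcal L^\pi g)\le\hat\pi|\mathcal L^\pi g|.\tag{5.1}$$

For Type II we have $P_a^\pi\ge P_a$ for all $a$. Since $\partial_ag\ge0$, this gives $\mathcal L^\pi g\ge\mathcal Lg\ge-\lambda$. As $\mathcal L^\pi g$ has mean zero, $\mathcal D\le2\lambda$.

For Type I we have $P_x^\pi\le P_x$ at every site, because the lower chain treats all sites outside $\Lambda$ as red and ignores the edges leaving $\Lambda$. For an edge, $P^\pi_e\le P_e$ except possibly on the following event $\mathcal F_e$: some cluster of $\omega\setminus e$ outside $S$ has more than $K$ sites in one column and contains no frozen blue site. Indeed, two clusters that both contain frozen blue sites count as connected in (2.2). Hence
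$$\mathcal L^\pi g\le\lambda+\sum_e\mathbf 1_{\mathcal F_e},\qquad \mathcal D\le2\lambda+2\sum_e\hat\pi(\mathcal F_e).$$

Given the other coordinates, $e$ is closed with probability at least $1-p$. In that case the cluster in $\mathcal F_e$ has a uniform non-red color, which differs from blue with probability at least $1/2$. Apply Lemma 3.4 to the pair $(\sigma,\sigma)$, together with Lemma 3.5 or, for monochromatic $\pi$, Lemma 3.3. Outside an event of probability $L^Ce^{-k}$, every connected set of sites that are neither red nor blue has at most $Ck$ sites per column. Taking $k=\lfloor cK\rfloor$ gives $\hat\pi(\mathcal F_e)\le L^Ce^{-cK}$; this bound is trivial if $k=0$. For both types, therefore,
$$\mathcal D\le L^C(\lambda+e^{-cK}).$$

It remains to pass from $g$ to $G$. For a free site $x$, sample edge sets for $\sigma$ and $\sigma^{x,b}$ so that they agree except on the edges at $x$. Go from one state to the other by closing the edges at $x$, recoloring $x$, and opening the new edges, one operation at a time.

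Each intermediate state has positive weight (2.1), and it differs from the initial state only at $x$ and its $2d$ edges. Its law is therefore at most $C\hat\pi$. An operation that changes $g$ flips a coordinate $a\in I$ with $0<P^\pi_a<1$, and then $P^\pi_a(1-P^\pi_a)\ge c$. By Cauchy–Schwarz,
$$\|\nabla G_s\|_\pi\le C\sum_{a\in I}\hat\pi\big(\partial_ag;\ 0<P^\pi_a<1\big)\le C(|I|\,\mathcal D)^{1/2}.\qquad∎$$

**Proposition 5.2.** *There is a constant $A$ such that, whenever $A\log L\le K\le(\log L)^2$, all trajectories of the lower chain coalesce by time $t_*=L^A$ with probability $1-o(1)$.*

*Proof.* Proposition 4.1 and Lemma 5.1 give
$$G(\text{all red})-G(\text{all blue})\le L^{C_1}\big(e^{-k}+e^{C_1k}(\lambda+e^{-cK})^{1/2}\big),$$
where $C_1$ and $c$ do not depend on $k$, $K$ or $\lambda$. Choose $k=\lceil(C_1+d+2)\log L\rceil$. Then choose $\lambda=L^{-A'}$ and $A>A'$, with $A'$ and $A$ large enough that the right side is at most $L^{-d-1}$.

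The left side is the expected difference of $M$ at time $T$ between two ordered trajectories. One starts from $\xi\equiv1$. The other starts from $S=\emptyset$ and $\omega=B$, where $B$ is Bernoulli bond percolation with parameter $p$. So the two differ at time $T$ with probability at most $|I|L^{-d-1}=o(1)$. Coalescence is permanent and $\mathbb P(T\le1/\lambda)\ge1/2$. Hence they agree at time $1/\lambda$ with probability $1-o(1)$.

With probability $1-o(1)$, every edge is updated before time $(\log L)^2$. An update opens an edge only if $\mathsf u>1-p$. Using the last uniform variable of each edge, we obtain a Bernoulli set $B$ that contains the open edges of every trajectory at that time. All trajectories then lie between the two starting states above. They coalesce by time $(\log L)^2+1/\lambda\le t_*$ with probability $1-o(1)$. ∎

### 5.2. The cluster chain

We next define a chain on colored states $(\sigma,\omega)$ in $\Lambda$. It uses the same clocks, and each update is a conditional resampling under $\hat\pi_\Lambda$.

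- *At a site $x$.* If $x$ has no open edge, resample its color. Otherwise, if its cluster is thin, give that cluster a uniform non-red color.
- *At an edge $e$.* Keeping $S$ fixed, jointly resample the state of $e$ and the colors of those thin clusters of $\omega\setminus e$ that contain a non-red endpoint of $e$.

This *cluster chain* is reversible for $\hat\pi_\Lambda$.

By (2.1), the probability that an update sets $\xi_a=1$ equals $P_a(\xi)$, with one exception. If the ends of $e$ lie in distinct thick clusters of $\omega\setminus e$ that have different colors, then $e$ is closed with probability $1$ instead of $1-p$. Driving the coordinates $\xi_a$ by the same uniform variables as before, we obtain:

**(D1)** the vector $\xi$ of the cluster chain stays above the trajectory of the lower chain started from $\xi\equiv0$;

**(D2)** as long as $\omega$ has no thick cluster, $\xi$ evolves exactly as the lower chain.

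**Proposition 5.3.** *If $A''$ is a large enough constant and $K=\lceil A''\log L\rceil$, then the cluster chain has spectral gap at least $L^{-C}$.*

*Proof.* Let $X$ start from an arbitrary state and let $X^*$ be stationary. The measure $\pi_\Lambda$ can be viewed as a monochromatic measure on $\mathbb Y$. By Lemmas 3.3 and 3.4, it has a thick non-red connected set with probability at most $L^Ce^{-K}$.

The expected number of updates by time $3t_*$ is $3t_*|I|$, and $t_*$ does not depend on $K$. So for $A''$ large, the following all hold with probability $1-o(1)$:

- $X^*$ has no thick cluster up to time $3t_*$;
- all trajectories of the lower chain coalesce during $[0,t_*]$, and also during $[t_*,2t_*]$;
- the clock of every site rings during $[2t_*,3t_*]$.

On this event, (D2) shows that $\xi(X^*)$ is a trajectory of the lower chain up to time $3t_*$. By (D1) and the first coalescence, $\xi(X_t)\ge\xi(X^*_t)$ for $t\in[t_*,3t_*]$. In particular, every open edge of $X_t$ is open in $X^*_t$, so $X_t$ has no thick cluster during this interval.

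By (D2) and the second coalescence, $\xi(X_t)=\xi(X_t^*)$ for $t\in[2t_*,3t_*]$. During this last interval the new colors in an update have the same law in both copies, and we choose them equal. Every site is recolored or is red when its clock rings, and agreement at a site is never lost. Hence $X_{3t_*}=X^*_{3t_*}$.

Thus the mixing time of the cluster chain is at most $3t_*$. By reversibility its gap is at least $c/t_*$ [LP]. ∎

### 5.3. Conclusion

Let $\mathscr E$ and $\mathscr E_{\rm cl}$ be the Dirichlet forms of the Glauber dynamics and of the cluster chain. The following comparison is proved in Appendix A.2.

**Lemma 5.4.** *For every function $f$ of $\sigma$ alone, $\mathscr E_{\rm cl}(f)\le L^Ce^{CK}\mathscr E(f)$.*

Take $K$ as in Proposition 5.3. For every such $f$,
$$\operatorname{Var}_{\pi_\Lambda}(f)\le L^C\mathscr E_{\rm cl}(f)\le L^C\mathscr E(f).$$
So the Glauber dynamics has gap at least $L^{-C}$. Since $\min_\sigma\pi_\Lambda(\sigma)\ge e^{-CL^d}$, the standard bound $t_{\rm mix}\le\mathrm{gap}^{-1}\log(4/\min_\sigma\pi_\Lambda(\sigma))$ from [LP] proves Theorem 1. ∎

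## Appendix A

### A.1. Proof of Lemma 3.4

By Lemma 3.2, only (C1) and (C2) remain.

An *item* is a connected pattern with $u=0$, fewer than $n$ edges and a nonempty box, labeled by one of the two configurations. The box of an item with $\ell$ edges has at most $\ell$ sites per column and diameter less than $\ell$. Increasing $C_0$ if necessary, at most $C_0^\ell$ such items have a given site in their box.

Fix a column $i$. A *tree* is a finite rooted tree of items such that the box of each child meets or is adjacent to the box of its parent, and the box of each leaf meets column $i$. Its *size* is the total number of edges in its items.

Put $z=\theta^{1/4}$. Let $\varphi(v)=2^{-b(v)}$, where $b(v)$ is the horizontal distance from $v$ to column $i$. We claim that
$$\sum_{\text{trees whose root box contains }v}z^{\rm size}\le\varphi(v).\tag{A.1}$$

We use induction on the maximal depth. Suppose that the root has $\ell$ edges and that its box is at horizontal distance $t$ from column $i$. Then $2^{-t}\le2^\ell\varphi(v)$. The box together with its neighbors has at most $(2d-1)\ell$ sites per column. So the sum of $\varphi$ over these sites is some $\Sigma\le16d\ell\,2^{-t}$.

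By induction, the sets of subtrees below the root have total weight at most $e^\Sigma$. If $t>0$, the root must have a child, and the bound improves to $e^\Sigma-1\le\Sigma e^\Sigma$. In both cases the weight is at most $2^{-t}e^{32d\ell}$. The left side of (A.1) is therefore at most
$$\varphi(v)\sum_{\ell\ge1}(2C_0e^{32d}z)^\ell\le\varphi(v),$$
provided $\beta_0$ is large.

Now let $J$ be a band of $k$ rows together with its neighbors, so that $\sum_{v\in J}\varphi(v)\le6dk$. Consider a family of items of total size $\ell\ge k$. If they are distinct bubbles of $\sigma$ and $\sigma'$, then one label carries at least half of the size, and the items with that label form a pattern with $u=0$. By Proposition 3.1 this has probability at most $\theta^{\ell/2}\le z^\ell\theta^{k/4}$, for any coupling.

By (A.1), the probability that some forest of distinct bubbles, with all root boxes meeting $J$, has size at least $k$ is at most
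$$\theta^{k/4}\exp\Big(\sum_{v\in J}\varphi(v)\Big)\le\theta^{k/4}e^{6dk}\le e^{-k}.$$
There are at most $L^C$ relevant choices of the column and the band. Assume that no such forest exists for any of them.

For (C2), take each cloud that meets both $J$ and column $i$. Choose a spanning tree of its bubbles, rooted at a bubble whose box meets $J$. Delete all branches that contain no box meeting column $i$. The resulting forest has size less than $k$, and this size bounds the number of sites of these clouds in column $i$.

For (C1), let $v,v'$ lie in the same cloud. Choose a band containing $v$, and let $i$ be the column of $v'$. A chain of distinct bubbles from $v$ to $v'$ is a tree, so its size is less than $k$. This size bounds the distance from $v$ to $v'$. ∎

### A.2. Proof of Lemma 5.4

All heat-bath probabilities are bounded below, so
$$\sum_{y,b}\pi_\Lambda\big[(f(\sigma^{y,b})-f(\sigma))^2\big]\le C\mathscr E(f).\tag{A.2}$$

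Each update of the cluster chain contributes an expected conditional variance to $\mathscr E_{\rm cl}$. Updates at sites with no open edge contribute at most $C\mathscr E(f)$ in total.

In an update at an edge $e$, every possible coloring is also possible with $e$ closed. The outcomes with $e$ closed each have conditional probability at least $c$, and any two of them differ by recoloring at most two thin clusters.

Write $Q_x$ for the cluster of $x$, and $\sigma^{Q_x,b}$ for $\sigma$ with $Q_x$ recolored to $b$. It therefore suffices to bound
$$\sum_{x\in\Lambda}\ \sum_{b\ne\text{red}}\hat\pi_\Lambda\big[(f(\sigma^{Q_x,b})-f(\sigma))^2;\ x\notin S,\ Q_x\text{ thin}\big].\tag{A.3}$$

Recolor $Q=Q_x$ one site at a time, in lexicographic order. For $y\in Q$, let $\sigma_{(y)}$ be the coloring just before $y$ is recolored. By Cauchy–Schwarz, the square in (A.3) is at most
$$|\Lambda|\sum_{y\in Q}\big(f(\sigma_{(y)}^{\,y,b})-f(\sigma_{(y)})\big)^2 .$$

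Obtain $\omega_{(y)}$ from $\omega$ by closing the edges that join the sites of $Q$ before $y$ to the rest of $Q$. Each of these edges has an endpoint in $Q\cap\{x_1=y_1\}$, so there are at most $2dK$ of them. By (2.1),
$$\hat\pi_\Lambda(\sigma,\omega)\le e^{2d\beta K}\hat\pi_\Lambda(\sigma_{(y)},\omega_{(y)}).$$

For fixed $y$ and $b$, the map $(\sigma,\omega)\mapsto(\sigma_{(y)},\omega_{(y)})$ is at most $2^{6dK}$-to-one. To see this, explore $Q$ from $y$. At each of its at most $3K$ sites with $|x_1-y_1|\le1$, record the states of the $2d$ incident edges. All other edges can be read from $\omega_{(y)}$. The record thus determines $\omega$ and $Q$. It also determines $\sigma$, because $y$ still has the original color of $Q$.

There are at most $|\Lambda|$ choices of $x\in Q$. So (A.3) is at most $|\Lambda|^2e^{CK}$ times the left side of (A.2), which proves the lemma. ∎
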